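\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{question}[thm]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathcal W}
\newcommand{\dist}{\textup{\textsf{d}}}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\sgn}{sgn}
\long\def\Announce#1#2#3{\medskip\par\noindent{\bf #1 \ref{#2}.} {\it #3}\par\medskip}

\begin{document}
\title[Proper cubulation of polynomial mapping tori]{Metrically proper cubulation of mapping tori of polynomial growth free group automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
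Let $G$ be the mapping torus of a polynomially growing automorphism of a finite-rank free group. We determine exactly when $G$ acts metrically properly on a CAT(0) cube complex. This happens if and only if a finite system of strict linear inequalities, read from the linear-growth mapping tori in $G$, has a solution. The system is solvable under the hypotheses that Hagen and Wise used to construct free actions, and for some groups that are not CAT(0). It is not solvable for Gersten's group.

The proof uses a properness criterion for graphs of groups, and a random regluing of walls that lets us prescribe translation lengths. The properness criterion also shows that a tubular group has a metrically proper cubical action exactly when it has a fortified equitable set.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}
Let $F$ be a free group of finite rank, let $\Phi\in\Out(F)$, and let $G=F\rtimes_\Phi\Z$. When $G$ is hyperbolic, it acts freely and cocompactly on a CAT(0) cube complex \cite{HW15}. In general, $G$ is hyperbolic relative to mapping tori of polynomially growing automorphisms \cite{DL}, and these are the subject of this paper.

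An action is \emph{metrically proper} if, for each $R$, only finitely many group elements move a given vertex a distance at most $R$. Our cube complexes may be infinite-dimensional and locally infinite. Admitting a metrically proper action on such a CAT(0) cube complex is Property PW in \cite{Cor}. A metrically proper action of a torsion-free group is free, but a free action need not be metrically proper.

Wise characterised the tubular groups with a free cubical action \cite{Wise}, and Button showed that all tubular free-by-cyclic groups have one \cite{Button}. The closest earlier result is due to Hagen and Wise \cite[Thm.~7.1]{HW}. They construct a free action when $\Phi$ grows polynomially, $G$ is \emph{unbranched}, and the groups at the bottom of the \emph{superlinear hierarchy} are virtually tubular. They also ask which $\Phi$ give a metrically proper action \cite[Question~1.3]{HW}. We answer this question for all polynomially growing $\Phi$.

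\subsection{The criterion}
Call $z\in G-F$ \emph{singular} if its centraliser $C_F(z)$ in $F$ is nonabelian.

\begin{defn}[Strictly convex]\label{defn:convex}
$G$ is \emph{strictly convex} if there are homomorphisms $\theta_z:C_G(z)\to\R$, one for each singular $z$, such that:
\begin{itemize}
\item $\theta_{gzg^{-1}}(ghg^{-1})=\theta_z(h)$ for all $g\in G$ and $h\in C_G(z)$;
\item $\theta_z(z')<\theta_{z'}(z')$ whenever $z,z'$ are singular and $\langle z,z'\rangle\cong\Z^2$.
\end{itemize}
\end{defn}

One should think of $\theta_z(z)$ as the translation length of $z$, and of $\theta_z(h)$ as the amount by which $h$ translates in the direction of $z$. The inequalities make translation length strictly convex along the singular elements of a $\Z^2$ subgroup.

\Announce{Theorem}{thm:main}{Let $\Phi\in\Out(F)$ have polynomial growth and let $G=F\rtimes_\Phi\Z$. The following are equivalent:
\begin{enumerate}
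\item $G$ acts metrically properly on a CAT(0) cube complex.
\item $G$ is strictly convex.
\item Each linear-growth terminal group in the superlinear hierarchy of a UPG power of $\Phi$ has a convex system.
\end{enumerate}}

The hierarchy is recalled in Section~\ref{sec:tori}. A \emph{convex system} (Definition~\ref{defn:system}) is a solution to finitely many strict linear inequalities with integer coefficients. In particular, superlinear growth creates no obstruction of its own. The theorem contains that of Hagen and Wise, with a stronger conclusion:

\Announce{Corollary}{cor:HW}{If $\Phi$ has polynomial growth, $G$ is unbranched, and the terminal groups are virtually tubular, then $G$ acts metrically properly on a CAT(0) cube complex.}

This covers the \emph{fast} automorphisms of \cite{HW}, which are generic among UPG automorphisms in the sense of that paper.

Section~\ref{sec:examples} has three examples. Gersten's group acts freely on a CAT(0) cube complex \cite{Wise}, but has no metrically proper action. There is also an unbranched $G$ with no metrically proper action. Finally, there is a branched $G$ that acts metrically properly, but only on infinite-dimensional cube complexes.

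The implication $(1)\Rightarrow(2)$ holds for every $\Phi$. We have not proved the converse for exponentially growing $\Phi$.

\begin{question}
Does every strictly convex free-by-cyclic group act metrically properly on a CAT(0) cube complex?
\end{question}

\subsection{Proper actions of graphs of groups}
As in \cite{HW}, we induct along the hierarchy, matching the translation lengths of the edge generators at each stage. Two ingredients are different.

First, we place each vertex complex in a single, usually infinite, cube, so that the edge spaces become convex. We then maintain a relative form of properness for the edge groups, which we call being \emph{enclosed}. Proposition~\ref{prop:combination} shows that this gives a proper action of the whole group, and that it passes to the edge groups of the next stage. The same proposition leads to:

\Announce{Theorem}{thm:tubular}{A tubular group acts metrically properly on a CAT(0) cube complex if and only if it has a fortified equitable set.}

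Equitable sets are due to Wise \cite{Wise}. Fortified ones were introduced by Woodhouse, who showed that they govern local finiteness of finite-dimensional cubulations \cite{Woo}.

Second, Hagen and Wise shorten an element by \emph{turning} the walls that cross its axis. They need all of these walls to \emph{exit} the axis, and this is why they assume that $G$ is unbranched. We borrow their turns, and also their idea of twisting walls in edge spaces \cite[Rem.~3.6, Sec.~6]{HW}. However, we only need most walls to exit. Proposition~\ref{prop:prescribe} arranges this by twisting at random in a finite cover.

\subsection{The linear case}
A linear-growth mapping torus is virtually a graph of groups with vertex groups of the form $F_w\times\Z$ and $\Z^2$. A convex system yields a polygonal norm on each $\Z^2$, with a corner in each singular direction. These norms must be induced by actions of the groups $F_w\times\Z$. In \cite{HW}, the corresponding step requires \emph{good edge measurements}. Lemma~\ref{lem:characters} avoids any such hypothesis by an explicit construction of finite covers of graphs.

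\subsection{Outline}
Section~\ref{sec:background} sets up the cubical tools. Section~\ref{sec:trees} proves the properness criterion, and Section~\ref{sec:lengths} prescribes translation lengths. Section~\ref{sec:tori} recalls the splittings of mapping tori and proves that strict convexity is necessary. Sections~\ref{sec:linear} and~\ref{sec:superlinear} prove sufficiency in the linear and superlinear cases. Section~\ref{sec:examples} treats tubular groups and the examples.

\section{Background}\label{sec:background}
All cube complexes below are CAT(0), all actions are cubical, and $\dist$ is the combinatorial metric on vertices. The letter $H$ denotes a torsion-free group, and \emph{proper} means metrically proper.

\subsection{Translation length}
For an automorphism $g$ of a cube complex $X$, let $\|g\|=\|g\|_X=\lim_n\dist(x,g^nx)/n$. A hyperplane \emph{cuts} $g$ if one of its halfspaces contains $g^nx$, and the other contains $g^{-n}x$, for all large $n$. Such a hyperplane has infinite $\langle g\rangle$--orbit, and only finitely many of its translates separate two given vertices. So the set $\W(g)$ of hyperplanes cutting $g$ does not depend on $x$, and $\W(g^k)=\W(g)$ for $k\neq0$.

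Suppose $\langle g\rangle$ acts without inversions in hyperplanes. By \cite{Hag}, $g$ either fixes a vertex or translates a combinatorial geodesic, its \emph{axis}. In the second case, $\W(g)$ is the set of hyperplanes crossing the axis, and $\langle g\rangle$ permutes it freely with $\|g\|$ orbits.

Cubical subdivision removes inversions and doubles distances, so $\|g\|$ is always rational. One can also remove inversions from $\langle g\rangle$ by passing to a power of $g$. Indeed, a hyperplane inverted by $g^k$ separates $x$ from $g^kx$, so such hyperplanes form finitely many $\langle g\rangle$--orbits, each of them finite.

Translation lengths add under products of actions. If $H'$ is normal of index $n$ in $H$ and acts on $X$, then $H$ has an \emph{induced} action on $X^n$ (see \cite[Lem.~2.8]{HW}). The subgroup $H'$ acts on one factor by the given action, and
\begin{equation}\label{eq:induce}
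\|g\|_{X^n}=\frac1n\sum_{h\in H'\backslash H}\|hg^nh^{-1}\|_X\qquad(g\in H).
\end{equation}

\subsection{Hamming cubes}
The \emph{Hamming cube} on a set $\W$ is the cube complex whose vertices are the finitely supported functions $\W\to\Z/2$, with two functions adjacent when they differ at one point. Its hyperplanes are indexed by $\W$, and its convex subcomplexes are called \emph{faces}.

Let $H$ act on $X$, and let $\sim$ be an invariant equivalence relation on the hyperplanes. Fix a vertex $x_0$. For a vertex $x$, let $\bar x$ assign to each class the parity of the number of its members that separate $x_0$ from $x$. The formula $g\cdot f=f\circ g^{-1}+\overline{gx_0}$ defines an action on the Hamming cube $X/{\sim}$ on the set of classes. The map $x\mapsto\bar x$ is equivariant, and
\begin{equation}\label{eq:merge}
\dist(\bar x,\bar y)=\#\{\text{classes with an odd number of members separating $x,y$}\}.
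\end{equation}
When $\sim$ is equality, we call $X/{\sim}$ the \emph{envelope} of $X$. It has the same hyperplanes as $X$ and contains $X$ isometrically.

For a nonzero homomorphism $\lambda:A\to\Z$, let $Q(\lambda)$ be the envelope of the line on which $A$ acts through $\lambda$. Its hyperplanes are indexed by $\Z$. Unit translation of the line gives an automorphism of $Q(\lambda)$ commuting with $A$, called the \emph{shift}. In a Hamming cube, the face spanned by an axis of $g$ is the envelope of that axis. So it is isomorphic to $Q(\lambda)$, where $\lambda:\langle g\rangle\to\Z$ sends $g$ to $\|g\|$.

Reflecting the line, and sorting the hyperplanes by their residues modulo $k$, give equivariant isomorphisms $Q(-\lambda)\cong Q(\lambda)$ and $Q(k\lambda)\cong Q(\lambda)^k$. Hence:

\begin{lem}\label{lem:standard}
If $\lambda,\lambda_1,\ldots,\lambda_k:A\to\Z$ are nonzero and proportional, and $|\lambda|=\sum_i|\lambda_i|$, then $Q(\lambda)\cong\prod_iQ(\lambda_i)$ equivariantly.
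\end{lem}

\subsection{Enclosed subgroups}
For a set $\mathcal U$ of hyperplanes, let $\dist_{\mathcal U}(x,y)$ be the number of hyperplanes that separate $x,y$ and are \emph{not} in $\mathcal U$.

\begin{defn}[Enclosed]\label{defn:enclosed}
Let $H$ act on $X$, let $K\leq H$, and let $\mathcal U$ be a $K$--invariant set of hyperplanes. Then $\mathcal U$ \emph{encloses} $K$ if, for some (equivalently, any) vertex $x$:
\begin{enumerate}[(E1)]
\item for each $R$, the set $\{h\in H:\dist_{\mathcal U}(x,hx)\leq R\}$ lies in finitely many cosets $Kh$;
\item if $a\in H-\{1\}$ and $\langle a\rangle\cap K=\{1\}$, then $\inf_{k\in\Z}\dist_{\mathcal U}(a^kx,a^{k+n}x)\to\infty$ as $n\to\infty$.
\end{enumerate}
An element $s\neq1$ is \emph{enclosed} if $\W(s)$ encloses $\langle s\rangle$.
\end{defn}

Let $Y$ be a nonempty $K$--invariant convex subcomplex, and let $\mathcal U$ be the set of hyperplanes crossing $Y$. We then write $\dist_Y$ for $\dist_{\mathcal U}$, and say that $Y$ encloses $K$ if $\mathcal U$ does. For $y\in Y$ we have $\dist_Y(y,hx)=\dist(x,h^{-1}Y)$. So (E1) says that a bounded set meets $hY$ for only finitely many cosets $hK$.

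Being enclosed is unchanged when $s$ is replaced by a conjugate or a nontrivial power. In checking (E2), we may replace $a$ by a nontrivial power.

\begin{lem}\label{lem:stable}
Properness, and the property that $s$ is enclosed, are preserved by subdividing, by passing to the envelope, and by taking the product with any other action. Let $H'$ be normal of finite index in $H$. If an action of $H'$ is proper, then so is the induced action. If a nontrivial power of $s$ is enclosed for the $H'$--action, then $s$ is enclosed for the induced action.
\end{lem}

\begin{proof}
The first three operations do not decrease $\dist$ or $\dist_{\W(s)}$ between the original vertices. For induction, consider the factor carrying the given action. Write $h\in H$ as $h'h_i$, with $h'\in H'$ and $h_i$ in a finite transversal, and note that $\dist(hx,h'x)$ is bounded. This gives properness and (E1). For (E2), pass to a power of $a$ lying in $H'$.
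\end{proof}

\begin{lem}\label{lem:plane}
Let $A\cong\Z^2$ act on $\prod_iQ(\lambda_i)$. If the $\lambda_i$ are not all proportional, the action is proper. If $s\neq1$ and $\lambda_i(s)=0$ for some $i$, then $s$ is enclosed.
\end{lem}

\begin{proof}
Take $x$ in the product of the lines. Then $\dist(x,ax)=\sum_i|\lambda_i(a)|$. If $\lambda_i(s)=0$, then $\dist_{\W(s)}(a^kx,a^{k+n}x)\geq|n\lambda_i(a)|$, and $\langle s\rangle$ has finite index in $\ker\lambda_i$.
\end{proof}

\subsection{Acylindrical actions}
Actions on trees are without inversions. Such an action is \emph{acylindrical} if all sufficiently long segments have trivial pointwise stabiliser. We use two standard consequences for torsion-free groups. The stabiliser of the axis of a hyperbolic element is infinite cyclic. Among the translates of finitely many axes, any two distinct ones overlap in length at most some constant $D$.

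\section{Proper actions for graphs of groups}\label{sec:trees}
Let $H$ act cocompactly on a tree $T$, with stabilisers $H_v$ and $H_e$.

\begin{defn}[Tree of cubes]
A \emph{tree of cubes} consists of the following data, chosen on orbit representatives and extended equivariantly:
\begin{itemize}
\item for each vertex or edge $\sigma$ of $T$, an action of $H_\sigma$ without inversions on a Hamming cube $Q_\sigma$;
\item for each edge $e$ and endpoint $v$, an $H_e$--equivariant identification of $Q_e$ with a face of $Q_v$.
\end{itemize}
Its total space $X$ is obtained from $\bigsqcup_vQ_v$ by attaching each $Q_e\times[0,1]$ along its two ends.
\end{defn}

Since the gluing is along convex subcomplexes, $X$ is a CAT(0) cube complex in which each $Q_v$ is convex. There is an equivariant cubical map $\pi:X\to T$. The hyperplanes $Q_e\times\{\frac12\}$ are called \emph{vertical}. Any other hyperplane $U$ meets each $Q_v$ in at most one hyperplane, and $\pi(U)$ is a subtree. It passes from $Q_v$ across an edge $e$ exactly when it crosses the face $Q_e\subset Q_v$.

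\begin{prop}[Combination]\label{prop:combination}
Suppose that $Q_e$ encloses $H_e$ for the action of $H_v$ on $Q_v$, whenever $e$ is incident to $v$. Then:
\begin{enumerate}[(a)]
\item Each bounded subset of $X$ meets only finitely many $Q_v$.
\item If some $H_v$ acts properly on $Q_v$, then $H$ acts properly on $X$.
\item If $s\in H_v$ is enclosed in $Q_v$, then it is enclosed in $X$.
\item If the action on $T$ is acylindrical, then every $T$--hyperbolic $q\in H$ is enclosed in $X$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{(a)} The vertices $v$ for which $Q_v$ meets a given ball span a bounded subtree. The ball meets $Q_v$ in a bounded set, and there are finitely many $H_v$--orbits of edges at $v$. So this subtree is locally finite by (E1), and hence finite.

\textbf{(b)} Let $x\in Q_v$. By (a), the elements $h$ with $\dist(x,hx)\leq R$ lie in finitely many cosets $h_iH_v$. Each coset contains finitely many of them.

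\textbf{(c)} Let $Y\subset Q_v$ be the face spanned by an axis, or a fixed vertex, of $s$. By (a), the elements $h$ such that $hY$ meets a given ball lie in finitely many cosets $h_iH_v$. Applying (E1) in $Q_v$ to each coset gives (E1) in $X$.

Let $a$ be as in (E2). If $a$ is $T$--hyperbolic, the vertical hyperplanes give (E2). Otherwise, among the vertices fixed by a nontrivial power of $a$, let $u$ be closest to $v$. Replace $a$ by that power. If $u=v$, use (E2) in $Q_v$. If not, let $e$ be the first edge of $[u,v]$, so that $\langle a\rangle\cap H_e=\{1\}$. A hyperplane crossing both $Q_u$ and $Y$ crosses $Q_e$. Thus $\dist_Y\geq\dist_{Q_e}$ on $Q_u$, and we use (E2) for $H_e\leq H_u$.

\textbf{(d)} Let $A\subset T$ be the axis of $q$. After passing to a power, $q$ has an axis in the convex subcomplex $\pi^{-1}(A)$. Let $Y$ be the convex hull of this axis. For a vertex $u$ of $T$, let $e(u)$ be the edge at $u$ pointing to the attracting end of $A$. We claim:
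\begin{equation}\label{eq:ending}
\text{at most $\|q\|$ hyperplanes cross $Y$ and $Q_u$, but not $Q_{e(u)}$.}
\end{equation}
If $u\notin A$, there are none. If $u\in A$ and $U$ is such a hyperplane, then $u$ is the last point of $\pi(U)\cap A$. So there is at most one in each $\langle q\rangle$--orbit, which proves the claim.

To check (E1), suppose $\dist(x,y)\leq R$ for some vertex $y\in hY$. Let $D$ bound the overlaps of distinct translates of $A$. Let $u_0=\pi(y),u_1,\ldots,u_{D+1}$ be consecutive vertices of $hA$, in the attracting direction. A hyperplane $U$ separating $y$ from $Q_{u_{D+1}}$ crosses $hY$, and $\pi(U)$ meets $[u_0,u_{D+1}]$ but misses $u_{D+1}$. By \eqref{eq:ending}, there are at most $(D+1)(\|q\|+1)$ such hyperplanes. So both $Q_{u_0}$ and $Q_{u_{D+1}}$ meet a ball about $x$ of radius independent of $h$. By (a), there are finitely many possibilities for $[u_0,u_{D+1}]$. This segment determines $hA$, and $\langle q\rangle$ has finite index in the stabiliser of $A$. This proves (E1).

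Let $a$ be as in (E2). If $a$ is $T$--hyperbolic, its axis has bounded overlap with $A$, and the vertical hyperplanes give (E2). Otherwise, follow the ray from a fixed vertex of $a$ to the attracting end of $A$. By acylindricity, we reach a vertex $u$ that is fixed by a nontrivial power of $a$, while no such power fixes $e(u)$. By \eqref{eq:ending}, $\dist_Y\geq\dist_{Q_{e(u)}}-\|q\|$ on $Q_u$. Now use (E2) for $H_{e(u)}\leq H_u$.
\end{proof}

\section{Prescribing translation lengths}\label{sec:lengths}
In this section, $H$ acts cocompactly and acylindrically on $T$, and $\mathcal Q$ is a finite set of $T$--hyperbolic elements whose axes lie in distinct $H$--orbits. Let $D$ bound the overlaps of distinct translates of these axes. \emph{Elliptic} means elliptic on $T$.

\subsection{Turns}
The next lemma is a version of the turns in \cite[Sec.~6]{HW}. By \eqref{eq:merge}, it needs no small-cancellation theory.

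Let $H'\leq H$ have finite index and act on a cube complex $X$, with an equivariant cubical map $\pi:X\to T$. Let $\mathcal A$ be an $H'$--invariant set of $H$--translates of axes of elements of $\mathcal Q$. For $A\in\mathcal A$, let $q_A$ generate its stabiliser in $H'$. Fix $\ell\geq0$ and an integer $M>\ell+3D$. A hyperplane $U$ is \emph{short along} $A$ if $\pi(U)\cap A$ is nonempty and has diameter at most $\ell$. Let $\sim$ be the $H'$--invariant equivalence relation generated by
$$U\sim q_A^MU\qquad\text{whenever $U$ is short along $A\in\mathcal A$.}$$

\begin{lem}[Turns]\label{lem:turns}
If $U\sim U'$ and $U\neq U'$, then $\pi(U)$ and $\pi(U')$ are disjoint. The geodesic between them contains a segment of length greater than $D$ of some member of $\mathcal A$.
\end{lem}

\begin{proof}
There is a chain $U=U_0,\ldots,U_k=U'$ with $U_{i-1}$ short along $A_i$ and $U_i=q_{A_i}^{Mn_i}U_{i-1}$. By combining steps, we may assume $n_i\neq0$ and $A_i\neq A_{i+1}$. Let $S_i=\pi(U_i)$, which is closed and connected.

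The intervals $S_{i-1}\cap A_i$ and $S_i\cap A_i$ are joined by a segment $\beta_i\subset A_i$ of length at least $M-\ell>3D$. It meets $S_{i-1}\cup S_i$ only in its endpoints. Join $\beta_i$ to $\beta_{i+1}$ by a geodesic $\alpha_i\subset S_i$. If $\alpha_i$ is not a point, then $\beta_i\alpha_i\beta_{i+1}$ has no backtrack. If it is a point, the backtrack lies in $A_i\cap A_{i+1}$, so has length at most $D$.

After tightening, each $\beta_i$ retains a segment of length greater than $D$. The resulting geodesic begins along $\beta_1$, so it leaves $S_0$ at once. It ends along $\beta_k$, so it meets $S_k$ only at its endpoint. The lemma follows.
\end{proof}

\begin{lem}[Raising]\label{lem:raise}
For any $L:\mathcal Q\to\Q_{\geq0}$, there are $n\geq1$ and an $H$--action on a cube complex such that $\|q\|=nL(q)$ for $q\in\mathcal Q$, and $\|g\|=0$ for elliptic $g$.
\end{lem}

\begin{proof}
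Fix $q\in\mathcal Q$. Take $X=T$, $H'=H$ and $\ell=0$, and let $\mathcal A$ consist of the translates of the axes of $\mathcal Q-\{q\}$. The edges of each member of $\mathcal A$ fall into finitely many classes. So the elements of $\mathcal Q-\{q\}$ have translation length $0$ on $T/{\sim}$, as do elliptic elements. By Lemma~\ref{lem:turns}, distinct edges of the axis of $q$ are inequivalent, so $\|q\|>0$. Take a product of suitably many copies of these actions, as $q$ varies.
\end{proof}

\subsection{Traps}
Let $X$ be a tree of cubes over $T$ in which each $Q_e$ is a finite product of cubes $Q(\lambda)$, for homomorphisms $\lambda:H_e\to\Z$. Let $\tau_e$ act as the shift on each factor. It commutes with $H_e$.

Orient the edges of $T$ invariantly. Given a function $j$ from edges to integers, form $X_j$ by precomposing the terminal attaching map of each $Q_e\times[0,1]$ with $\tau_e^{j(e)}$. This does not change the faces $Q_e\subset Q_v$. Any subgroup of $H$ preserving $j$ acts on $X_j$.

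\begin{defn}[Trap]
A directed segment $[u,v]$ of $T$ is a \emph{trap} if there is $m$ with the following property. For each hyperplane $W$ of $Q_u$, one can choose values $j(e)\in\{0,\ldots,m\}$ on the edges of $[u,v]$ so that the hyperplane of $X_j$ containing $W$ misses $Q_v$.
\end{defn}

\begin{prop}[Prescribed lengths]\label{prop:prescribe}
Suppose that edge stabilisers are separable in $H$, and that the axis of each $q\in\mathcal Q$ contains a trap in each of its two directions. For any $L:\mathcal Q\to\Q_{>0}$, there are $n\geq1$ and an $H$--action on a cube complex $Z$ such that
$$\|g\|_{X\times Z}=n\|g\|_X\ \text{ for elliptic }g,\qquad \|q\|_{X\times Z}=nL(q)\ \text{ for }q\in\mathcal Q.$$
\end{prop}

\begin{proof}
Fix $0<\epsilon<\min L$. We first construct $n_1\geq 1$ and an $H$--action on a cube complex $Z_1$ with
\begin{equation}\label{eq:lower}
\|g\|_{Z_1}=n_1\|g\|_X\ \text{ for elliptic }g,\qquad\|q\|_{Z_1}\leq\epsilon n_1\ \text{ for }q\in\mathcal Q.
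\end{equation}

\textbf{Constants.} Choose a trap in each direction on each axis. Let $m$ work for all of them, let $k$ bound their lengths, and put $p=(m+1)^{-k}$.

For $q\in\mathcal Q$ with axis $A$, choose vertices $x_e\in Q_e$ for the edges $e$ of $A$, equivariantly under $\langle q\rangle$. For a vertex $v\in A$, consider the points $\tau_e^ix_e\in Q_v$, where $0\leq i\leq m$ and $e$ is one of the two edges of $A$ at $v$. Let $\mathcal B_{q,v}$ be the finite set of hyperplanes of $Q_v$ separating two of these points. Let $B$ be the sum of $|\mathcal B_{q,v}|$ over all $q$, and all $v$ in one period of $q$. Choose $N$ with $2B(1-p)^N\leq\epsilon$. Then choose $\ell$ so that every directed segment of length $\ell$ in one of the axes contains $N$ edge-disjoint translates of the chosen trap in that direction.

\textbf{A random twisting.} By separability, there is a normal subgroup $H'\leq H$, of finite index $n_1$, such that the edges of any segment of length $2\ell$ in one of the axes lie in distinct $H'$--orbits. By normality, the same holds for all $H$--translates of the axes. Choose an $H'$--invariant function $j$ at random, by giving the orbits of edges independent uniform values in $\{0,\ldots,m\}$.

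Let $q\in\mathcal Q$ have axis $A$, let $h\in H$ and $v\in A$, and let $W\in\mathcal B_{q,v}$. Call $(q,h,v,W)$ \emph{bad} if the hyperplane of $X_j$ containing $hW$ reaches one of the two vertices of $hA$ at distance $\ell$ from $hv$. To reach either one, it must pass through $N$ traps. Condition on the values of $j$ on the edges between $hv$ and a given trap. If the hyperplane has arrived at the trap, then it stops there with probability at least $p$. So the tuple is bad with probability at most $2(1-p)^N$.

Let $h$ range over a transversal for $H'$, and let $v$ range over one period of $q^{n_1}$. This gives $n_1^2B$ tuples. Hence we can fix $j$ so that at most $\epsilon n_1^2$ of them are bad.

\textbf{Turning.} Apply Lemma~\ref{lem:turns} to the $H'$--action on $X_j$, with $2\ell$ in place of $\ell$, and with $\mathcal A$ the set of all $H$--translates of the axes. Distinct hyperplanes crossing $Q_v$ are inequivalent, so $Q_v$ embeds isometrically in $X_j/{\sim}$. Thus elliptic elements of $H'$ have the same translation length on $X_j/{\sim}$ as on $X$.

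Let $q'=hq^{n_1}h^{-1}\in H'$. Join the $1$--cubes $\{hx_e\}\times[0,1]$ of $X_j$ by geodesics in the vertex cubes, to obtain a $q'$--invariant path. It crosses only vertical hyperplanes and hyperplanes containing some $hW$ with $W\in\mathcal B_{q,v}$. These are short along $hA$, except for those coming from bad tuples. The short ones form finitely many $\langle q'\rangle$--orbits, and hence lie in finitely many $\sim$--classes. By \eqref{eq:merge}, the translation length of $q'$ on $X_j/{\sim}$ is at most the number of bad tuples with the given $q$ and $h$ in one period.

Let $Z_1$ be induced from $X_j/{\sim}$. Then \eqref{eq:induce} gives \eqref{eq:lower}.

\textbf{Conclusion.} For large $i$, put $X'=X\times Z_1^i$ and $n_2=1+in_1$. Elliptic elements satisfy $\|g\|_{X'}=n_2\|g\|_X$, and $\|q\|_{X'}<n_2L(q)$ for $q\in\mathcal Q$. Apply Lemma~\ref{lem:raise} to the function $n_2L(q)-\|q\|_{X'}$, obtaining $n_3$ and a complex $Z_2$. Then $(X')^{n_3}\times Z_2$ has $X$ as a factor, and has the required translation lengths with $n=n_2n_3$.
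\end{proof}

\section{Mapping tori and strict convexity}\label{sec:tori}
Write $G=F\rtimes_\Phi\langle t\rangle$, and let $\chi:G\to\Z$ have kernel $F$ and $\chi(t)=1$. A polynomially growing $\Phi$ is \emph{UPG} if it acts unipotently on $H_1(F)$. Every polynomially growing $\Phi$ has a UPG power \cite[Cor.~5.7.6]{BFH}, whose mapping torus is normal of finite index in $G$.

\subsection{Splittings}
The first splitting is due to Macura \cite{Mac}. We use it as in \cite[Prop.~2.5]{AHK}, with acylindricity from \cite[Lem.~5.2]{KV}; see also \cite[Sec.~4.2]{HW}.

\begin{prop}[Superlinear splitting]\label{prop:cyclic}
Let $\Phi$ be UPG, with growth of degree $d\geq2$. Then $G$ acts cocompactly and acylindrically on a tree, and each edge stabiliser is generated by an element of $Ft$. Each vertex stabiliser is a mapping torus $F_v\rtimes\langle t_v\rangle$ with UPG monodromy of degree less than $d$. Here $F_v\leq F$ has finite rank, possibly zero, and $t_v\in Ft$.
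\end{prop}

Iterating gives the \emph{superlinear hierarchy}. Its \emph{terminal groups} have monodromy that is trivial or of linear growth. The second splitting comes from \cite[Prop.~5.2.2]{AM} and \cite{DT}. We use it in the form given in \cite[Prop.~4.11, Sec.~4.3]{HW}.

\begin{prop}[Torus splitting]\label{prop:torus}
Let $\Phi$ be UPG of linear growth. Then $G$ acts cocompactly and acylindrically on a bipartite tree, whose black and white vertices satisfy the following.
\begin{enumerate}
\item For white $w$, we have $G_w=F_w\times\langle t_w\rangle$, where $F_w\leq F$ is nonabelian of finite rank and $t_w\in Ft$.
\item For black $b$, we have $G_b=\langle r_b\rangle\times\langle t_b\rangle$, where $r_b\in F-\{1\}$ and $t_b\in Ft$. The group $G_b$ fixes all edges at $b$, and $b$ is not a leaf.
\item As $b$ ranges over the neighbours of $w$, the groups $\langle r_b\rangle$ are distinct maximal cyclic subgroups of $F_w$, and $G_b=\langle r_b,t_w\rangle$.
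\item As $w$ ranges over the neighbours of $b$, the elements $t_w$ are distinct.
\end{enumerate}
\end{prop}

We choose $r_b$ and $t_b$ equivariantly. By (2) and cocompactness, black vertices have finite valence.

\begin{defn}[Convex system]\label{defn:system}
A \emph{convex system} is a conjugation-equivariant family of homomorphisms $\theta_w:G_w\to\R$, indexed by the white vertices, such that
$$\theta_w(t_{w'})<\theta_{w'}(t_{w'})$$
whenever $w\neq w'$ have a common neighbour.
\end{defn}

There is one unknown in $H^1(G_w;\R)$ for each orbit of white vertices, and there are finitely many orbits of inequalities. So if a convex system exists, then a rational one does. Adding a common multiple of $\chi$ to all $\theta_w$ preserves the inequalities.

\begin{lem}\label{lem:separable}
If $K\leq G$ is not contained in $F$, and $K\cap F$ is finitely generated, then $K$ is separable in $G$.
\end{lem}

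\begin{proof}
For each characteristic finite-index subgroup $F'\leq F$, the subgroup $F'K$ has finite index in $G$. Suppose $g$ lies in all of these. Multiplying by an element of $K$, we may assume $g\in F$. Then $g\in F'(K\cap F)$ for all $F'$, so $g\in K$ by M.~Hall's theorem \cite{Hall}.
\end{proof}

\subsection{Necessity}
The homomorphisms in the next proposition are instances of the transfer character of a commensurating action; see \cite{Cor}. For related uses of the hyperplanes cutting an element to study its centraliser, see \cite{Gen}.

\begin{prop}[Obstruction]\label{prop:obstruction}
Let $H$ act properly and without inversions on a cube complex. There is a conjugation-equivariant family of homomorphisms $\theta_z:C_H(z)\to\Z$, for $z\neq1$, with $\theta_z(z)=\|z\|$ and the following property. Suppose $a,h\in C_H(z)$, and no nonzero power of $a$ commutes with a nonzero power of $h$. Then some hyperplane cuts $a$ but not $z$, and $\theta_z(a)<\|a\|$.
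\end{prop}

\begin{proof}
For $U\in\W(z)$, let $U^+$ be the halfspace containing $z^nx$ for all large $n$. The group $C_H(z)$ preserves $\W(z)$ and these orientations. Put $P(x)=\{U\in\W(z):x\in U^+\}$ and
$$\theta_z(g)=|P(gx)-P(x)|-|P(x)-P(gx)|.$$
The signed count of hyperplanes of $\W(z)$ crossed between two vertices is additive and $C_H(z)$--invariant. So $\theta_z$ is a homomorphism and does not depend on $x$. Equivariance follows, and taking $x$ on an axis of $z$ gives $\theta_z(z)=\|z\|$.

Now take $x$ on an axis of $a$. Suppose $\W(a)\subset\W(z)$, so that $\dist_{\W(z)}(x,a^nx)=0$ for all $n$. The permutations of $\W(z)$ commuting with $z$ form the virtually abelian group $\Z\wr\mathrm{Sym}(\|z\|)$. Hence there is $k\geq1$ such that $a^k$ and $h^k$ commute as permutations of $\W(z)$. Let $g_n=a^{kn}h^ka^{-kn}$. Then $P(g_nx)=P(h^kx)$. Since $\dist_{\W(z)}$ is a $C_H(z)$--invariant pseudometric, we also have $\dist_{\W(z)}(x,g_nx)\leq\dist_{\W(z)}(x,h^kx)$. Thus $\dist(x,g_nx)\leq\dist(x,h^kx)$ for all $n$. By properness, two of the $g_n$ coincide, contrary to the hypothesis.

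So $\W(a)\not\subset\W(z)$. Since $\W(z)$ is $a$--invariant, one of the $\|a\|$ hyperplanes separating $x$ from $ax$ is not in $\W(z)$. Hence $\theta_z(a)<\|a\|$.
\end{proof}

\begin{cor}\label{cor:necessary}
For any $\Phi\in\Out(F)$, if $G$ acts properly on a cube complex, then $G$ is strictly convex.
\end{cor}

\begin{proof}
Subdivide, and use the homomorphisms above. Let $z,z'$ be singular with $\langle z,z'\rangle\cong\Z^2$. Choose $r\neq1$ in $F\cap\langle z,z'\rangle$, and choose $h\in C_F(z)$ not commuting with $r$. If $h^k$ commutes with $(z')^m$ for some $k,m\neq0$, then it commutes with $r^m$, which is impossible in a free group. So $\theta_z(z')<\|z'\|=\theta_{z'}(z')$.
\end{proof}

\section{The linear case}\label{sec:linear}
The induction requires more than a proper action. Call $s\in Ft$ \emph{rigid} in $G$ if $C_G(s)$ is not cyclic.

\begin{defn}[Adjustable]\label{defn:adjustable}
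$G$ is \emph{adjustable} if the following holds for every union $\mathcal S\subset Ft$ of finitely many conjugacy classes. There is a positive rational class function $L_0$ on the rigid elements of $\mathcal S$ such that, for every class function $L:\mathcal S\to\Q_{>0}$ extending $L_0$, there are $n\geq1$ and a proper $G$--action on a cube complex in which each $s\in\mathcal S$ is enclosed and $\|s\|=nL(s)$.
\end{defn}

In checking this, we may enlarge $\mathcal S$. In an acylindrical action on a tree, a hyperbolic element of $Ft$ generates the stabiliser of its axis, since it is not a proper power. So it is not rigid. Moreover, non-conjugate hyperbolic elements of $Ft$ have axes in distinct orbits.

\subsection{Convex functions}
\begin{lem}\label{lem:function}
Let $K_0\subset K\subset\Z$ be finite and nonempty. For $k\in K_0$, let $a_k$ be an affine function with rational coefficients, and suppose that $a_k(k')<a_{k'}(k')$ for distinct $k,k'\in K_0$. Then there is a function
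$$f(x)=c+\sum_{\kappa\in K'}m_\kappa|x-\kappa|,$$
with $K\subset K'\subset\Q$ finite, $c\in\Q$ and $m_\kappa\in\Q_{>0}$, such that for each $k\in K_0$ we have $f(k)=a_k(k)$, and $\sum_{\kappa\neq k}m_\kappa\sgn(k-\kappa)$ is the slope of $a_k$.
\end{lem}

\begin{proof}
Let $h(x)=\sum_{\kappa\in K}|x-\kappa|$. Let $h_k$ be the affine function that agrees with $h(x)-|x-k|$ near $k$. For small rational $\epsilon>0$, the convex piecewise linear function
$$\epsilon h+\max_{k\in K_0}(a_k-\epsilon h_k)$$
equals $a_k(x)+\epsilon|x-k|$ near each $k\in K_0$, and has a corner at each point of $K$. Add a nonnegative multiple of $\max(0,x-\max K-1)$ or of $\max(0,\min K-1-x)$, so that the slopes at $\pm\infty$ become opposite. The result has the stated form. The displayed sum of signs is the mean of its two slopes at $k$, which is the slope of $a_k$.
\end{proof}

\subsection{Virtual characters}
Let $E$ be a free group with a finite basis, let $\Gamma$ be the corresponding rose, and let $\widetilde\Gamma$ be the Cayley tree. A \emph{virtual character} is a homomorphism $\psi$ from a finite-index subgroup of $E$ to $\Q$. We extend it to all of $E$ by $\psi(u)=\psi(u^k)/k$. A \emph{weighted family} $\Psi$ is a finite list of virtual characters $\psi$ with weights $\mu_\psi\in\Q_{>0}$. Its \emph{distribution at} $u$ is the measure $\sum_{\psi(u)\neq0}\mu_\psi\delta_{\psi(u)}$ on $\Q-\{0\}$.

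\begin{lem}[Prescribed distributions]\label{lem:characters}
Let $p_1,\ldots,p_k\in E$ generate pairwise non-conjugate maximal cyclic subgroups. Let $\theta:E\to\Q$ be a homomorphism. For each $i$, let $\nu_i$ be a finitely supported measure on $\Q-\{0\}$, with rational weights, such that $\int s\,d\nu_i(s)=\theta(p_i)$. Let $R\geq0$. Then there is a weighted family $\Psi$ such that:
\begin{enumerate}
\item The distribution at each conjugate of $p_i$ is $\nu_i$.
\item If $u,u'$ are conjugates of elements of $\{p_i\}$, and their axes in $\widetilde\Gamma$ are distinct and at distance at most $R$, then no $\psi\in\Psi$ is nonzero on both.
\end{enumerate}
\end{lem}

\begin{proof}
By rescaling weights and values, we may assume that $\theta$ is integral and that $\nu_i=\sum_l\delta_{s_{il}}$ for nonzero integers $s_{il}$. Thus $\sum_ls_{il}=\theta(p_i)$. Put $S=\sum_{i,l}|s_{il}|$. We may also assume that each $p_i$ is cyclically reduced.

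A \emph{line of type $i$} is the oriented axis of a conjugate of $p_i$. Distinct lines overlap in length at most some $D$. The lines of type $i$ through an oriented edge of $\widetilde\Gamma$ correspond to the occurrences in $p_i$ of its label and the inverse label. Give such a line the sign $+$ or $-$ accordingly.

\textbf{Strands.} Choose a finite list of oriented edges $\epsilon_j$ of $\widetilde\Gamma$ such that, for each basis element $x$, each of $x,x^{-1}$ labels at least $S$ of them, and the difference between these two numbers is $\theta(x)$. In each line through $\epsilon_j$, choose a segment that spells a power of the corresponding $p_i$ and extends more than $D+R$ beyond $\epsilon_j$ on both sides. Call it a \emph{strand}. Let $B_j$ be the union of $\epsilon_j$ and its strands, and regard the trees $B_j$ as disjoint. The endpoints of the strands are distinct leaves. The signs of all the strands of type $i$ sum to $\theta(p_i)$.

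\textbf{Cycles.} For each $i,l$, select a group of $|s_{il}|$ strands of type $i$ and sign $\sgn(s_{il})$. Do this so that each $B_j$ contains at most one selected strand. This is possible because each type and sign occurs in at least $S$ of the trees. The unselected strands of type $i$, if there are any, form one further group, whose signs sum to $0$.

Order each group cyclically. Join the end of each strand to the start of the next by a new arc spelling a positive power of $p_i$. This gives a finite graph $Z$ immersed in $\Gamma$, with one cycle for each group. Call the cycles $\gamma_{il}$ of selected strands \emph{special}. They are embedded and pairwise disjoint. Choose the arcs so that each $\gamma_{il}$ spells $p_i^N$, for a common $N$.

Attach finite trees to $Z$ so that it is still immersed and every vertex within distance $R$ of $Z$ has full valence. Then add edges to obtain a finite, possibly disconnected, cover $\widehat\Gamma\to\Gamma$, as in \cite{Sta}.

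\textbf{Characters.} Let $c$ be the $1$--cocycle on $\widehat\Gamma$ that counts signed passages through the edges $\epsilon_j\subset B_j$. An elevation of $p_i$ through one of these edges follows a strand, so it is one of the cycles just built. Hence $c(\gamma_{il})=s_{il}$, and $c$ vanishes on every other elevation of each $p_i$.

For each vertex $y$ of $\widehat\Gamma$, let $\psi_y$ be the restriction of $Nc$ to $\pi_1(\widehat\Gamma,y)\leq E$, with weight $1/N$. Then $\psi_y(p_i)=s_{il}$ for each of the $N$ vertices $y$ at which $\gamma_{il}$ begins to spell $p_i$, and $\psi_y(p_i)=0$ for all other $y$. Conjugation permutes the $\psi_y$, so (1) holds.

Suppose that $\psi_y$ is nonzero on both $u$ and $u'$. Under the covering $\widetilde\Gamma\to\widehat\Gamma$ based at $y$, both axes map onto special cycles. So the axes are disjoint, and the geodesic between them maps to an immersed path that leaves a special cycle and ends on a special cycle. Suppose that this path has length at most $R$. It cannot enter an attached tree, since it could not return. It therefore leaves a selected strand inside some $B_j$, and is too short to reach a leaf of $B_j$. Since $B_j$ is a tree containing only one selected strand, the path cannot end on a special cycle. This contradiction proves (2).
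\end{proof}

\subsection{Proper actions from convex systems}
\begin{prop}\label{prop:linear}
Suppose that $\Phi$ is trivial, or that $\Phi$ is UPG of linear growth and $G$ has a convex system. Then $G$ is adjustable.
\end{prop}

\begin{proof}
If $G\cong\Z$, act on a line. If $G\cong\Z^2$, every element is rigid. In that case use Lemma~\ref{lem:plane}, with homomorphisms chosen so that each $s\in\mathcal S$ is killed by one of them, and let $L_0$ be the resulting translation length.

From now on, $F$ is nonabelian. Let $T$ be the tree of Proposition~\ref{prop:torus}, with a rational convex system $(\theta_w)$. If $\Phi$ is trivial, let $T$ be a single white vertex and let $\theta_w=0$. Fix $\mathcal S$, enlarged to contain some $t_w$. Its rigid elements are exactly its elliptic elements.

\textbf{Adding leaves.} Suppose that $s=ut_w\in\mathcal S$, with $u\in F_w$, fixes no black vertex. Choose a maximal cyclic subgroup $\langle r\rangle\leq F_w$ containing $u$. Attach an orbit of black leaves, one of which is adjacent to $w$ and has stabiliser $\langle r,t_w\rangle$. Apart from creating leaves, this preserves all the properties in Proposition~\ref{prop:torus}, and it adds no inequalities. So we may assume that each elliptic element of $\mathcal S$ fixes a black vertex. For one representative $s$ of each elliptic class, choose such a vertex $b$, and say that $gsg^{-1}$ is \emph{marked} at $gb$ for all $g\in G$.

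\textbf{Norms on the black groups.} Fix $b$. For each neighbour $w$, write $t_w=r_b^{k_w}t_b$. Let $K_0$ be the set of these $k_w$. Let $K$ consist of $K_0$ and those $k$ for which $r_b^kt_b$ is marked at $b$. Let $a_{k_w}$ be the affine function with $a_{k_w}(k)=\theta_w(r_b^kt_b)$ for $k\in\Z$. The convex system provides the hypothesis of Lemma~\ref{lem:function}. Apply that lemma, equivariantly in $b$, to obtain
$$f_b(x)=c_b+\sum_{\kappa\in K'_b}m_{b,\kappa}|x-\kappa|.$$
Define $\lambda_{b,\kappa}(r_b^xt_b^y)=x-\kappa y$, and put
$$N_b=c_b|\chi|+\sum_\kappa m_{b,\kappa}|\lambda_{b,\kappa}|:G_b\to\Q.$$
For a neighbour $w$ of $b$, let $\nu_{b,w}$ be the measure that has weight $m_{b,\kappa}|k_w-\kappa|$ at $1/(k_w-\kappa)$, for each $\kappa\neq k_w$. Write $|\nu_{b,w}|$ for its total weight. The conclusions of Lemma~\ref{lem:function} become
\begin{equation}\label{eq:moments}
\int s\,d\nu_{b,w}(s)=\theta_w(r_b),\qquad c_b+|\nu_{b,w}|=\theta_w(t_w).
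\end{equation}

\textbf{Characters of the white groups.} Let $w$ be a representative of an orbit of white vertices. Call a pair of distinct neighbours $b,b'$ of $w$ \emph{used} if it lies on the axis of an element of $\mathcal S$. There are finitely many $G_w$--orbits of used pairs. So for used pairs, the axes of $r_b$ and $r_{b'}$ in a Cayley tree of $F_w$ are within some distance $R$. Lemma~\ref{lem:characters} and \eqref{eq:moments} give a weighted family $\Psi_w$ on $F_w$ with distribution $\nu_{b,w}$ at each $r_b$, and such that
\begin{equation}\label{eq:used}
\psi(r_b)=0\ \text{ or }\ \psi(r_{b'})=0\qquad\text{for all $\psi\in\Psi_w$ and all used pairs $b,b'$.}
\end{equation}

Add $C\chi$ to every $\theta_w$ and add $C$ to every $c_b$, for a large integer $C$. This preserves \eqref{eq:moments}. It makes each $c_b$ positive, and makes $\theta_w(t_w)$ exceed the total weight of $\Psi_w$. Add the zero character to $\Psi_w$, with the weight that makes the total equal to $\theta_w(t_w)$. By \eqref{eq:moments}, the members of $\Psi_w$ that vanish on $r_b$ now have total weight $c_b$.

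Define $L_0(s)=N_b(s)$ when $s$ is marked at $b$. Let $L$ be any extension of $L_0$ as in Definition~\ref{defn:adjustable}.

\textbf{The vertex cubes.} Let $F_w'$ be a finite-index subgroup of $F_w$ on which all $\psi\in\Psi_w$ are homomorphisms. By Lemma~\ref{lem:separable}, there is a normal finite-index subgroup $G'\leq G$ such that $G'_w:=G'\cap G_w$ lies in $F'_w\times\langle t_w\rangle$ for each representative $w$. Write $G'_b=G'\cap G_b$. Below, $n$ is a sufficiently divisible positive integer. Put
$$Q_b=Q(nc_b\chi)\times\prod_{\kappa\in K'_b}Q(nm_{b,\kappa}\lambda_{b,\kappa}).$$
We call its factors the \emph{$\chi$--factor} and the \emph{$\kappa$--factors}. Each $g\in G'_b$ has translation length $nN_b(g)$ on $Q_b$.

Apply Lemma~\ref{lem:raise} to the action of $F_w$ on its Cayley tree, with $\mathcal Q$ representing the conjugacy classes of the $r_b$. Take a product of the resulting action with copies of the Cayley tree, subdivide, and pass to the envelope. With a suitable choice of the function in that lemma, we obtain an $F_w$--action without inversions on a Hamming cube $V_w$ such that
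$$\|r_b\|_{V_w}=nm_{b,k_w}\qquad\text{for each neighbour $b$ of $w$.}$$
Since the Cayley tree occurs as a factor, each $r_b$ is enclosed in $V_w$. Let $Y_b\subset V_w$ be the face spanned by an axis of $r_b$.

Let $G'_w$ act on $V_w$ through the projection to $F_w$. For $\psi\in\Psi_w$, define $\lambda_\psi:G'_w\to\Z$ by $\lambda_\psi(ut_w^y)=n\mu_\psi(y+\psi(u))$. Put
$$Q_w=V_w\times\prod_{\psi\in\Psi_w}Q(\lambda_\psi).$$
For the other $G'$--orbits of white vertices, transport these actions by conjugation in $G$.

\textbf{Gluing.} We claim that the face $Y_b\times\prod_\psi Q(\lambda_\psi)$ is $G'_b$--equivariantly isomorphic to $Q_b$. Note that $\lambda_{b,\kappa}(r_b^xt_w^y)=x+(k_w-\kappa)y$. So, by Lemma~\ref{lem:standard}:
\begin{itemize}
\item $Y_b$ is isomorphic to the $k_w$--factor.
\item If $\psi(r_b)=0$, then $\lambda_\psi=n\mu_\psi\chi$ on $G'_b$. These $\psi$ have total weight $c_b$, so together they give the $\chi$--factor.
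\item If $\psi(r_b)=1/(k_w-\kappa)$, then $\lambda_\psi=n\mu_\psi\lambda_{b,\kappa}/(k_w-\kappa)$ on $G'_b$. These $\psi$ have total weight $m_{b,\kappa}|k_w-\kappa|$, so together they give the $\kappa$--factor.
\end{itemize}
This proves the claim. Taking $Q_e=Q_b$ for each edge $e$ at $b$, we obtain a tree of cubes $X$ for the $G'$--action on $T$.

The face $Q_e$ encloses $G'_b$ in $Q_b$ trivially. It encloses $G'_b$ in $Q_w$ because $r_b$ is enclosed in $V_w$, and $G_b$ is the preimage of $\langle r_b\rangle$ under $G_w\to F_w$. By Lemma~\ref{lem:plane}, $G'_b$ acts properly on $Q_b$, and a power of each element marked at $b$ is enclosed there. By Proposition~\ref{prop:combination}, $G'$ acts properly on $X$, and each $s\in\mathcal S$ has a nontrivial power that is enclosed in $X$.

\textbf{Traps.} Let $b,w,b',w'$ be consecutive vertices, in either direction, on the axis of an element of $\mathcal S$. Let $U$ be a hyperplane of $Q_b$. Twisting moves hyperplanes only within their factors. A nonempty $G'_b$--invariant set of hyperplanes in one factor is a union of residue classes in $\Z$. So a twist of bounded size on the edge $[b,w]$ can move any hyperplane of that factor into the set, while avoiding any given finite subset. There are three cases.
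\begin{enumerate}[(i)]
\item \emph{$U$ is in the $k_w$--factor.} The edges of the axis of $r_b$ in a Cayley tree factor give an invariant set of hyperplanes of $Y_b$. Only finitely many of these cut $r_{b'}$. After a bounded twist, $U$ therefore misses $Q_{b'}$.
\item \emph{$U$ is in the $\chi$--factor.} The distribution $\nu_{b',w}$ provides $\psi\in\Psi_w$ such that $Q(\lambda_\psi)$ is part of the $k_{w'}$--factor of $Q_{b'}$. Then $\psi(r_{b'})\neq0$, so $\psi(r_b)=0$ by \eqref{eq:used}. Thus $Q(\lambda_\psi)$ is part of the $\chi$--factor of $Q_b$. After a bounded twist, $U$ arrives at $b'$ in case (i).
\item \emph{$U$ is in any other factor.} Then $U$ lies in some $Q(\lambda_\psi)$ with $\psi(r_b)\neq0$. By \eqref{eq:used}, $\psi(r_{b'})=0$, so $U$ arrives at $b'$ in case (ii).
\end{enumerate}
Hence any segment of length $6$ in the axis that starts at a black vertex is a trap.

\textbf{Conclusion.} The axes of the hyperbolic elements of $\mathcal S$ form finitely many $G'$--orbits. From each orbit, choose one axis, belonging to $s$ say, and a positive power $s^k\in G'$. Let $\mathcal Q$ consist of these powers, and assign $s^k$ the number $nkL(s)$. Edge stabilisers are separable by Lemma~\ref{lem:separable}. So Proposition~\ref{prop:prescribe} gives $n'$ and a $G'$--action on $X\times Z$ in which
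$$\|s^k\|=n'nkL(s)\qquad\text{for all $s\in\mathcal S$ and $k\geq1$ with $s^k\in G'$.}$$
By \eqref{eq:induce} and Lemma~\ref{lem:stable}, the induced $G$--action is proper, and each $s\in\mathcal S$ is enclosed and has translation length $[G:G']n'nL(s)$.
\end{proof}

\section{The superlinear case}\label{sec:superlinear}
\begin{prop}[Inductive step]\label{prop:step}
Let $G$ act on a tree $T$ as in Proposition~\ref{prop:cyclic}. If the vertex stabilisers are adjustable, then so is $G$.
\end{prop}

\begin{proof}
Enlarge $\mathcal S$ so that it contains the generator $t_e\in Ft$ of every edge stabiliser. Put $\mathcal S_v=\mathcal S\cap G_v$.

\textbf{Rigid elements.} Let $s\in\mathcal S$ be elliptic, with fixed subtree $T_s$. Every edge $e$ of $T_s$ has $t_e=s$. So an element taking one edge of $T_s$ to another centralises $s$, and hence $C_G(s)$ acts cocompactly on $T_s$. It follows that each $\mathcal S_v$ is a union of finitely many $G_v$--conjugacy classes.

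By acylindricity, $T_s$ is bounded, so $C_G(s)$ fixes a vertex $v(s)\in T_s$. For any other vertex $v$ of $T_s$, the group $C_{G_v}(s)$ fixes an edge, and is therefore cyclic. Thus if $s$ is rigid in $G$, then it is rigid in exactly one vertex stabiliser, namely $G_{v(s)}$. If $s$ is not rigid in $G$, then it is rigid in none.

Choose functions $L_0^v$ for the pairs $(G_v,\mathcal S_v)$, equivariantly in $v$. For rigid $s$, define $L_0(s)=L_0^{v(s)}(s)$. Let $L$ extend $L_0$. Then the restriction of $L$ to $\mathcal S_v$ extends $L_0^v$, for every $v$.

\textbf{Gluing.} Adjustability gives actions of the vertex groups. Take products of copies, subdivide, and pass to envelopes. By Lemma~\ref{lem:stable}, we obtain proper actions without inversions on Hamming cubes $Q_v$, and a common $n$, such that each $s\in\mathcal S_v$ is enclosed and $\|s\|=nL(s)$.

Let $Q_e=Q(\lambda)$, where $\lambda(t_e)=nL(t_e)$. At each endpoint of $e$, identify $Q_e$ with the face spanned by an axis of $t_e$. This gives a tree of cubes $X$. By Proposition~\ref{prop:combination}, $G$ acts properly on $X$, and every $s\in\mathcal S$ is enclosed.

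\textbf{Traps.} By acylindricity, each directed axis in $T$ contains consecutive edges $e,e'$ with $G_e\cap G_{e'}=\{1\}$. Let $v$ be their common vertex. Apply (E2) to $t_e$ and the face $Q_{e'}\subset Q_v$. This gives $m$ such that, among any $m+1$ consecutive hyperplanes of $Q_e$, at least one does not cross $Q_{e'}$. So the segment $ee'$ is a trap.

\textbf{Conclusion.} Let $\mathcal Q$ represent the hyperbolic conjugacy classes in $\mathcal S$. Edge stabilisers are separable by Lemma~\ref{lem:separable}. Apply Proposition~\ref{prop:prescribe} with the function $nL$. On $X\times Z$, every $s\in\mathcal S$ has translation length $n'nL(s)$, for a common $n'$. Lemma~\ref{lem:stable} completes the proof.
\end{proof}

\begin{thm}\label{thm:main}
Let $\Phi\in\Out(F)$ have polynomial growth and let $G=F\rtimes_\Phi\Z$. The following are equivalent:
\begin{enumerate}
\item $G$ acts metrically properly on a CAT(0) cube complex.
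\item $G$ is strictly convex.
\item Each linear-growth terminal group in the superlinear hierarchy of a UPG power of $\Phi$ has a convex system.
\end{enumerate}
\end{thm}

\begin{proof}
Corollary~\ref{cor:necessary} shows that (1) implies (2).

Assume (2), and consider the torus splitting of a terminal group. Each $t_w$ is singular in $G$, and $G_w\leq C_G(t_w)$. If $w\neq w'$ have a common neighbour, then $\langle t_w,t_{w'}\rangle\cong\Z^2$. So the restrictions $\theta_w=\theta_{t_w}|_{G_w}$ form a convex system, and (3) holds.

Assume (3). The terminal groups are adjustable by Proposition~\ref{prop:linear}. By Proposition~\ref{prop:step} and induction on the degree of growth, the mapping torus of the UPG power is adjustable. In particular, it has a proper action. Inducing this action to $G$ gives (1).
\end{proof}

By \cite[Lem.~4.25]{HW}, which is taken from \cite{BGGH}, $G$ is \emph{unbranched} exactly when every black vertex has valence $2$ in the torus splittings of the terminal groups. A group is \emph{tubular} if it is the fundamental group of a finite graph of groups with $\Z^2$ vertex groups and $\Z$ edge groups.

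\begin{cor}\label{cor:HW}
If $\Phi$ has polynomial growth, $G$ is unbranched, and the terminal groups are virtually tubular, then $G$ acts metrically properly on a CAT(0) cube complex.
\end{cor}

\begin{proof}
We find a convex system for a linear-growth terminal group. The first step follows the proof of \cite[Prop.~5.7]{HW}. Let $G_1$ be a normal tubular subgroup of finite index in the terminal group, with Bass--Serre tree $S$. Fix a white vertex $w$, let $F_1=F_w\cap G_1$, and let $z\in G_1$ be a positive power of $t_w$.

The element $z$ is elliptic on $S$. Otherwise, $F_1$ would translate its axis, and $[F_1,F_1]$ would lie in a cyclic edge stabiliser. Since $\chi(z)\neq0$, the group $F_1$ acts on the fixed tree of $z$ with trivial edge stabilisers and cyclic vertex stabilisers.

Let $b$ be a neighbour of $w$, and let $w'$ be the other neighbour of $b$. Then $z$ and a power of $t_{w'}$ are commuting elliptic elements, so they have a common fixed vertex. This vertex is fixed by a nontrivial power of $r_b$, so its stabiliser in $F_1$ is $\langle r_b\rangle\cap F_1$. Hence representatives of the $F_1$--conjugacy classes of the groups $\langle r_b\rangle\cap F_1$ are distinct factors in a free product decomposition of $F_1$.

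Any $F_w$--invariant choice of real values for the $r_b$ is therefore realised by a homomorphism $F_1\to\R$. Averaging over $F_w/F_1$ shows that it is realised by a homomorphism $F_w\to\R$. Since $t_{w'}=r_b^kt_w$ with $k\neq0$, we can choose $\theta_w$ so that $\theta_w(t_w)=0$ and $\theta_w(t_{w'})=-1$ for all such $w'$. This is a convex system.
\end{proof}

\section{Tubular groups and examples}\label{sec:examples}
\subsection{Tubular groups}
An \emph{equitable set} \cite{Wise} for a tubular group $H$ amounts to a finite list of nonzero homomorphisms $\lambda_{v,i}:H_v\to\Z$ for each vertex group. The sums $\sum_i|\lambda_{v,i}|$ are required to be norms, and to agree on the edge groups. (The homomorphisms are intersection numbers with Wise's curves.) The set is \emph{fortified} \cite{Woo} if each edge group at $v$ is killed by some $\lambda_{v,i}$.

\begin{thm}\label{thm:tubular}
A tubular group acts metrically properly on a CAT(0) cube complex if and only if it has a fortified equitable set.
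\end{thm}

\begin{proof}
Given such a set, let $Q_v=\prod_iQ(\lambda_{v,i})$. Each edge generator has the same translation length at the two ends of its edge. So the faces spanned by its axes can be identified, giving a tree of cubes. The action is proper by Lemma~\ref{lem:plane} and Proposition~\ref{prop:combination}.

Conversely, let $H$ act properly and without inversions, and let $A=H_v$. The hyperplanes that separate points of an orbit $Ax$ lie in finitely many $A$--orbits. Let $U$ be one of them, with stabiliser $K\leq A$ and a halfspace $U^+$. Put $P=\{aK:x\in aU^+\}\subset A/K$. The orbit of $U$ contributes $|P\mathbin{\triangle}aP|$ to $\dist(x,ax)$. In particular, $P$ has finite boundary in a Cayley graph of $A/K$.

If $P$ is finite or cofinite, then this contribution is bounded, and $U$ cuts no element of $A$. Otherwise $A/K$ is two-ended, and $P$ contains exactly one end. In that case the contribution is $|\lambda(a)|+O(1)$ for a nonzero homomorphism $\lambda:A\to\Z$, and $U$ cuts $a$ exactly when $\lambda(a)\neq0$. Let the $\lambda_{v,i}$ be the homomorphisms that arise. Then $\|a\|=\sum_i|\lambda_{v,i}(a)|$, so they form an equitable set.

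Let $z$ generate the stabiliser of an edge $[v,v']$ of the Bass--Serre tree. Choose $a\in H_v$ and $h\in H_{v'}$ with no nonzero powers in $\langle z\rangle$. By normal forms in $H_v*_{\langle z\rangle}H_{v'}$, no nonzero powers of $a$ and $h$ commute. By Proposition~\ref{prop:obstruction}, some hyperplane cuts $a$ but not $z$. The corresponding $\lambda_{v,i}$ kills $z$.
\end{proof}

\subsection{Three mapping tori}
In each example, $F=\langle a,b,c\rangle$, and conjugation $g\mapsto tgt^{-1}$ is the given automorphism.

\begin{exmp}[Free but not proper]
Gersten's group \cite{Ger} is given by $a\mapsto a$, $b\mapsto ba$, $c\mapsto ca^2$. The element $t$ commutes with $a$ and $bab^{-1}$, so it is singular. It is conjugate to both $z=at$ and $a^2t$. Strict convexity would give
$$2\theta_z(z)=\theta_z(t)+\theta_z(a^2t)<\theta_t(t)+\theta_{a^2t}(a^2t)=2\theta_z(z).$$
So this group has no metrically proper action on a CAT(0) cube complex of any dimension.
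\end{exmp}

\begin{exmp}[Unbranched but not proper]
Let $a\mapsto a$, $b\mapsto b$, $c\mapsto c[a,b]$. The torus splitting has one white vertex group $\langle a,b,c[a,b]c^{-1}\rangle\times\langle t\rangle$ and one black vertex, of valence $2$. So $G$ is unbranched. The singular element $z=[a,b]t=c^{-1}tc$ commutes with $t$. Since $\theta_t$ kills $[a,b]$, we get $\theta_t(z)=\theta_t(t)=\theta_z(z)$. So $G$ is not strictly convex, and tubularity cannot simply be deleted from Corollary~\ref{cor:HW}.
\end{exmp}

\begin{exmp}[Proper but not CAT(0)]
Let $a\mapsto a$, $b\mapsto ba^4$, $c\mapsto a^{-1}ca^2$. Then
$$G=\langle a,t,b,c\mid[a,t],\ b^{-1}tb=a^4t,\ c^{-1}(at)c=a^2t\rangle$$
is tubular. It is branched, since $\langle a,t\rangle$ contains the four singular elements $t,at,a^2t,a^4t$. The norm
$$a^xt^y\mapsto|x|+2|x-y|+|x-2y|+2|x-4y|$$
takes the value $12$ on $t$ and $a^4t$, and the value $8$ on $at$ and $a^2t$. It defines a fortified equitable set, so $G$ acts metrically properly on a CAT(0) cube complex.

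Suppose that $G$ acted properly by semisimple isometries on a complete CAT(0) space. By the flat torus theorem \cite[Thm.~II.7.1]{BH}, the squared translation length of $a^kt$ would be a quadratic polynomial in $k$ with positive leading coefficient. The relations would place its minimum both at $k=2$ and at $k=3/2$. So there is no such action. Automorphisms of finite-dimensional CAT(0) cube complexes are semisimple \cite{Bri}, so infinite dimension cannot be avoided in Theorem~\ref{thm:main}.
\end{exmp}

\end{document}
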